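# Order-invariant first-order logic collapses on bounded degree and with two variables, but is not Hanf local

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bednarczyk and Grange proved that order-invariant *two-variable* logic is contained in first-order logic (FO) on classes of *bounded degree*. We show that either restriction suffices on its own. On bounded degree, all of order-invariant FO collapses to FO. On arbitrary finite structures, order-invariant two-variable logic is contained in FO. We also show that, without either restriction, order-invariant FO is not Hanf local.

## 1. Introduction

Vocabularies are finite and relational, and structures are finite unless stated otherwise. Adjacency, distance and degree refer to the Gaifman graph. We write $N_r(S)$ for the set of elements at distance at most $r$ from $S$, and $A[X]$ for the substructure induced on $X$. Equivalence for FO sentences of quantifier rank at most $k$ is written $\equiv_k$.

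A sentence over $\sigma\cup\{<\}$ is *order-invariant on a class* $\mathcal C$ of $\sigma$-structures if, on each $A\in\mathcal C$, it has the same truth value for all linear orders $<$. It is *order-invariant* if this holds on the class of all finite structures. Gurevich showed that order-invariant sentences can express properties that FO cannot [14, Thm. 5.3].

### Previous results

**Bounded degree.** Benedikt and Segoufin [4] showed that order-invariant FO is contained in monadic second-order logic on bounded degree. Containment in FO was known for these fragments:

- successor-invariant FO (Grange [10]);
- order-invariant two-variable logic $\mathrm{FO}^2$, also with counting (Bednarczyk and Grange [3, §5]);
- order-invariant cluster FO (Ghasemi and Grange [8]);
- local-order-invariant FO (Aoki [1, 2], building on [8, 15]).

The collapse of the full logic is stated as a conjecture in [3, §6], and as open in [8] and, in November 2026, in [2].

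**Two variables.** Zeume and Harwath [18] asked whether order-invariant $\mathrm{FO}^2$ is contained in FO on all finite structures. Bednarczyk and Grange conjectured that it is not. They gave a separating sentence that is invariant on a particular class only [3, §4].

**Locality.** Write $A\leftrightarrows_r B$ if some bijection $f:A\to B$ satisfies $(A[N_r(a)],a)\cong(B[N_r(fa)],fa)$ for all $a$. A property is *Hanf local* if it is preserved by $\leftrightarrows_r$ for some $r$. Every FO property is Hanf local [7]. Grohe and Schwentick [11] proved that order-invariant FO has the weaker property of Gaifman locality. Whether it is Hanf local remained open [3, §1], [12].

### New results

We settle all three questions.

**Theorem A.** *For all $\sigma,d,k$ there is $q$ such that any two $\sigma$-structures $A\equiv_q B$ of degree at most $d$ have linear orders with $(A,<)\equiv_k(B,<')$. Consequently, if $\mathcal C$ has bounded degree, every FO sentence that is order-invariant on $\mathcal C$ is equivalent on $\mathcal C$ to an FO sentence without order.*

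**Theorem B.** *Every order-invariant $\mathrm{FO}^2$ sentence is equivalent, on all finite structures, to an FO sentence without order. The translation is computable.*

**Theorem C.** *There is an order-invariant FO sentence $\varphi$ such that for every $r$ there are finite structures $A\leftrightarrows_r B$ with $A\models\varphi$ and $B\not\models\varphi$.*

Theorem A implies all the bounded-degree containments listed above. With Seese's theorem that FO sentences can be evaluated in linear time on bounded degree [17], it gives the same bound for each fixed order-invariant sentence. Our proof does not give a computable bound on $q$. Theorem B refutes the conjecture of Bednarczyk and Grange.

The three proofs are independent, and notation is local to each section.

## 2. Bounded degree: proof of Theorem A

We sort the elements by a vector of heights that changes slowly along edges. The rank-$k$ theory of the ordered structure then depends only on the theories of finitely many overlapping *charts*. One chart will be isomorphic in $A$ and $B$. Every other chart consists of small components, ordered in a way we do not control. We hide that disorder between two copies of a fixed absorbing structure.

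Layering an order by distance comes from [11]. Planting ordered configurations at frequent neighbourhood types comes from [3].

Fix $\sigma$, $d$ and $k\ge1$, and put
$$R=2^{k+1}+1,\qquad n=(d+1)^{2R},\qquad H=\{0,\dots,R\}^n .$$
We give $H$ the maximum metric. In degree at most $d$, a ball of radius $r$ has at most $(d+1)^r$ elements.

### 2.1 Landscapes and charts

A *landscape* is a triple $L=(A,h,\prec)$ consisting of:

- a possibly empty $\sigma$-structure $A$;
- a linear order $\prec$ on $A$;
- a *height* $h=(h_1,\dots,h_n):A\to H$ such that adjacent elements of $A$ have heights at distance at most $1$.

We regard $L$ as a relational structure with a unary predicate for each value in $H$. Adjacency and distance in a landscape always refer to the $\sigma$-relations alone.

Let
$$H_0=\{p\in H: p_i<R\text{ for all }i\},\qquad H_i=\{p\in H:p_i>0\}\quad(1\le i\le n).$$
The *chart* $L|_i$ is the substructure of $L$ induced on $h^{-1}(H_i)$.

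The linear order $<_L$ on $A$ compares heights lexicographically, and compares elements of equal height by $\prec$.

**Lemma 1 (gluing).** *Let $L=(A,h,\prec)$ and $L'=(A',h',\prec')$ be landscapes with $L|_i\equiv_k L'|_i$ for $0\le i\le n$. Then $(A,<_L)\equiv_k(A',<_{L'})$.*

*Proof.* The ball of radius $2^k$ around any $p\in H$ lies in some $H_i$. Indeed, if $p_i>2^k$ for some $i$, it lies in $H_i$. Otherwise all its points have coordinates at most $2^{k+1}<R$, so it lies in $H_0$.

We describe a strategy for Duplicator in the $k$-round Ehrenfeucht–Fraïssé game. She always answers with an element of the same height. She groups the moves into *clusters*, and calls the height of the first move of a cluster its *root*. To each cluster she assigns an index $i$ such that $H_i$ contains the ball of radius $2^k$ around the root. Within the cluster she follows a winning strategy for a separate $k$-round game on $L|_i$ and $L'|_i$.

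After round $j$ she maintains:

1. heights in different clusters are at distance greater than $2^{k-j}$;
2. heights in a cluster are within $2^k-2^{k-j}$ of its root.

Suppose Spoiler plays an element of height $p$ in round $j$. If $p$ is farther than $2^{k-j}$ from every earlier height, she starts a new cluster.

Otherwise she adds the move to a cluster containing a height within $2^{k-j}$ of $p$. The distance from $p$ to the root is then at most $2^k-2^{k-j+1}+2^{k-j}=2^k-2^{k-j}$. So the move lies in that cluster's chart, and she can answer there. The distance from $p$ to every other cluster exceeds $2^{k-j+1}-2^{k-j}=2^{k-j}$. Both conditions are therefore maintained.

After $k$ rounds, the moves in one cluster preserve equality, $\sigma$, heights and $\prec$. Hence they also preserve the derived orders. Elements in different clusters have heights at distance greater than $1$. In both structures they are therefore distinct and non-adjacent, and their heights determine their order. The play is a partial isomorphism. ∎

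### 2.2 An absorbing landscape

The *sum* $L+L'$ is the disjoint union in which $L$ precedes $L'$ in $\prec$. Clearly $(L+L')|_i=L|_i+L'|_i$. We use three standard facts.

- $\equiv_k$ is a congruence for $+$, by playing on the summands separately.
- $L\equiv_k L'$ implies $L|_i\equiv_k L'|_i$, since winning strategies preserve heights.
- For $m=2^k$, the sums of $m$ and of $m+1$ copies of $L$ are $\equiv_k$-equivalent. Duplicator chooses the copy by her strategy on linear orders of lengths $m$ and $m+1$ [14, Thm. 3.6], and plays the same element of $L$ in it.

The next lemma is a standard property of the minimal ideal of a finite aperiodic monoid.

**Lemma 2 (absorption).** *Let $\mathcal P$ be a class of landscapes that contains the empty one and is closed under $+$. There is $J\in\mathcal P$ such that $J+P+J\equiv_k J$ for every $P\in\mathcal P$.*

*Proof.* The quotient $M=\mathcal P/{\equiv_k}$ is a finite monoid satisfying $u^m=u^{m+1}$. Let $z$ be the product of all elements of $M$, in some order, and let $x\in M$. Since $zxz$ is one of the factors, $z=a(zxz)b$ for some $a,b\in M$.

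Iterating $z=(azx)\,z\,b$ gives $z=(azx)^m z\,b^m$, so $zb=z$. Hence $z=a\,z\,(xz)$. Iterating this gives $z=a^m z(xz)^m$, so $zxz=z$. Take $J$ in the class $z$. ∎

The *type* of an element $x$ of a $\sigma$-structure $A$ is the isomorphism type of $(A[N_{2R}(x)],x)$. Let $\mathcal T$ be the finite set of types that occur in degree at most $d$.

For $\mathcal F\subseteq\mathcal T$, an *$\mathcal F$-patch* is a landscape with the following two properties.

- Its $\sigma$-structure is a disjoint union of *cells*, each of which is a ball whose type, with respect to a chosen centre, is in $\mathcal F$.
- Every element at distance exactly $2R$ from the centre of its cell has height $(0,\dots,0)$.

The centres are not marked in the vocabulary, and $\prec$ may interleave the cells arbitrarily.

The $\mathcal F$-patches satisfy the hypothesis of Lemma 2. For each $\mathcal F$, fix a patch $J_{\mathcal F}$ given by that lemma. There are finitely many sets $\mathcal F$, so some number $s=s(\sigma,d,k)$ bounds the number of cells of every $J_{\mathcal F}$.

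### 2.3 Planting the absorbing patch

Fix $\mathcal F$, write $J=J_{\mathcal F}$, and let $A$ have degree at most $d$. An *$\mathcal F$-frame* in $A$ consists of:

- a set $S\subseteq A$ containing every element whose type is not in $\mathcal F$;
- an embedding of the $\sigma$-structure of $J+J$ into $A$, as an induced substructure, which maps the centre of each cell to some $x\in S$ and maps that cell onto $N_{2R}(x)$.

Elements in the image of the embedding are called *planted*.

A colouring $c:A\to\{1,\dots,n\}$ is *proper* if distinct elements at distance at most $2R$ get different colours. Each element has fewer than $n$ others within that distance. So every proper partial colouring extends greedily to a proper colouring.

Given a frame and a proper colouring $c$, put $X_i=c^{-1}(i)$ and
$$g_i(v)=\max\Bigl\{0,\ \min\bigl\{R-\operatorname{dist}(v,X_i),\ \operatorname{dist}(v,S)-2R\bigr\}\Bigr\},$$
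where distances may be infinite. Each $g_i$ takes values in $\{0,\dots,R\}$, changes by at most $1$ along an edge, and vanishes on $N_{2R}(S)$.

Give the planted elements their heights from $J+J$. Give every other element $v$ the height $g(v)=(g_1(v),\dots,g_n(v))$. A planted element with an unplanted neighbour is at distance exactly $2R$ from its centre, so its height is zero and agrees with $g$. The resulting map $h$ is therefore a valid height.

Let $\prec$ list the first copy of $J$ in its own order, then the unplanted elements in any order, then the second copy of $J$ in its own order. We say that $L=(A,h,\prec)$ is *built from* the frame and the colouring.

**Lemma 3.** *For every such $L$:*

1. *the universe of $L|_0$ is contained in $N_{3R}(S)$;*
2. *$L|_i\equiv_k J|_i$ for $1\le i\le n$.*

*Proof.* (1) If $\operatorname{dist}(v,S)>3R$, then $v$ is unplanted and $h_{c(v)}(v)=R$.

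(2) Fix $i$, and let
$$U=\{v:g_i(v)>0\}=\{v:\operatorname{dist}(v,X_i)<R\text{ and }\operatorname{dist}(v,S)>2R\}.$$
This is the set of unplanted elements of $L|_i$. A planted element with $h_i>0$ is at distance less than $2R$ from its centre, so all its neighbours are planted. Hence
$$L|_i\;\cong\;J|_i+L[U]+J|_i .\tag{$*$}$$

We show that $L[U]\cong P|_i$ for some $\mathcal F$-patch $P$. For $x\in X_i$, let $U_x=U\cap N_{R-1}(x)$. These sets cover $U$. Since $c$ is proper, they are pairwise disjoint and no edge joins two of them. If $U_x\neq\emptyset$, then $x\notin S$, so the type of $x$ is in $\mathcal F$.

For each $x$ with $U_x\neq\emptyset$, take a separate copy of $A[N_{2R}(x)]$ with the heights
$$
\begin{aligned}
h^x_j(v)&=\min\{g_j(v),\ 2R-\operatorname{dist}(v,x)\}\qquad (j\ne i),\\
h^x_i(v)&=\min\{g_i(v),\ \max\{0,\,R-\operatorname{dist}(v,x)\}\}.
\end{aligned}
$$
These functions change by at most $1$ along edges and vanish at distance $2R$ from $x$. Moreover, $h^x_i(v)>0$ exactly when $v\in U_x$.

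On $U_x$ we have $h^x=g$. For $j\neq i$, this holds because $2R-\operatorname{dist}(v,x)>R$. For $j=i$, it holds because $x$ is the element of $X_i$ nearest to $v$, so that $g_i(v)\le R-\operatorname{dist}(v,x)$.

Let $P$ be the disjoint union of these copies. Order the union of the copies of the sets $U_x$ as $U$ is ordered in $L$, and extend this to any linear order on $P$. Then $P$ is an $\mathcal F$-patch and $P|_i\cong L[U]$. By $(*)$ and the choice of $J$,
$$L|_i\cong(J+P+J)|_i\equiv_k J|_i.\qquad∎$$

### 2.4 Proof of Theorem A

Let $t=2s(d+1)^{4R+1}+1$. Given $A$ of degree at most $d$, let $\mathcal F$ be the set of types with at least $t$ occurrences in $A$, and let $J=J_{\mathcal F}$.

**A small frame in $A$.** For each of the at most $2s$ cells of $J+J$, choose an element of $A$ of the corresponding type, so that the chosen elements are pairwise at distance greater than $4R+1$. The value of $t$ allows a greedy choice. The $2R$-balls of the chosen elements are disjoint and pairwise non-adjacent.

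Let $S$ consist of the chosen elements and all elements whose type is not in $\mathcal F$. This gives an $\mathcal F$-frame with $|S|\le 2s+t|\mathcal T|$. Fix a proper colouring $c$, and let $L=(A,h,\prec)$ be built from this frame and $c$.

**Transfer to $B$.** Let $\bar a$ enumerate $S$. Consider the following statement, which holds in $A$:

> There is a tuple $\bar x$ whose $5R$-neighbourhood is isomorphic to that of $\bar a$ by a map sending $\bar a$ to $\bar x$, and every element outside $\bar x$ has its type in $\mathcal F$.

Both $|S|$ and the degree are bounded. So this is an FO sentence of quantifier rank at most some $q=q(\sigma,d,k)$.

Let $B\equiv_q A$ have degree at most $d$. Then there are $S'\subseteq B$ and an isomorphism
$$f:A[N_{5R}(S)]\to B[N_{5R}(S')]\quad\text{with}\quad f(S)=S',$$
and all elements of $B\setminus S'$ have types in $\mathcal F$. The map $f$ preserves distance to $S$. It carries the frame in $A$ to an $\mathcal F$-frame in $B$.

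Colour $N_{4R}(S')$ by $c\circ f^{-1}$. This partial colouring is proper, because any path of length at most $2R$ between two of its elements stays in $N_{5R}(S')$. Extend it to a proper colouring of $B$. Build $L'=(B,h',\prec')$ from this frame and colouring, ordering the unplanted elements so that $f$ carries $\prec$ to $\prec'$.

**Comparison of the charts.** Let $v\in N_{3R}(S)$. If $v$ is planted, then $h'(fv)=h(v)$ by construction. Otherwise $h(v)$ is determined by $\operatorname{dist}(v,S)$ and the coloured ball $N_R(v)\subseteq N_{4R}(S)$. Both are preserved by $f$, so again $h'(fv)=h(v)$.

By Lemma 3(1), $f$ therefore restricts to an isomorphism $L|_0\cong L'|_0$. By Lemma 3(2), $L|_i\equiv_k J|_i\equiv_k L'|_i$ for $i\ge1$. Lemma 1 gives $(A,<_L)\equiv_k(B,<_{L'})$, which is the first assertion.

**The collapse.** Let $\varphi$ have rank at most $k$ and be order-invariant on a class $\mathcal C$ of degree at most $d$. By the first assertion, $\equiv_q$-equivalent members of $\mathcal C$ agree on $\varphi$. There are finitely many $\equiv_q$-classes, and each is FO-definable. On $\mathcal C$, the sentence $\varphi$ is equivalent to the disjunction of the sentences defining the classes that contain a member of $\mathcal C$ satisfying $\varphi$. ∎

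Constants and free variables can be encoded by singleton unary predicates without changing the degree. The collapse therefore extends to them.

## 3. Two variables: proof of Theorem B

We replace the linear order by an ordered partition with boundedly many classes. We then remove the partition by interpolation. Structures in this section are nonempty.

We use two classical theorems.

- **Finite model property** [16, 9]. Every satisfiable relational $\mathrm{FO}^2$ sentence with equality has a finite model.
- **Craig interpolation** [6]. If $\alpha\models\beta$ over all structures, finite or infinite, then $\alpha\models\psi\models\beta$ for some FO sentence $\psi$ in their common vocabulary.

The combinatorial tool is the quasi-kernel theorem of Chvátal and Lovász [5], in the following form.

**Lemma 4.** *Every finite loopless digraph has a labelling $\lambda$ of its vertices by $\{0,1,2\}$ such that each vertex with an out-neighbour of the same label also has an out-neighbour of smaller label.*

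*Proof.* We show by induction on the number of vertices that some independent set $I$ is reachable from every vertex in at most two steps. Delete a vertex $v$ and its in-neighbours, and take such a set $I'$ in the remaining digraph. If $v$ has an arc into $I'$, let $I=I'$. Otherwise let $I=I'\cup\{v\}$.

Let $\lambda(u)$ be the directed distance from $u$ to $I$. No arc joins two vertices of label $0$, and every other vertex has an out-neighbour of smaller label. ∎

**Lemma 5.** *From an $\mathrm{FO}^2$ sentence $\varphi$ over $\sigma\cup\{<\}$ one can compute new unary predicates $\bar P$ and $\mathrm{FO}^2$ sentences $\gamma,\varphi^*$ over $\sigma\cup\bar P$ such that:*

1. *every finite $\sigma$-structure has an expansion satisfying $\gamma$;*
2. *for every finite $(A,\bar P)\models\gamma$ there is a linear order $<$ on $A$ such that $(A,<)\models\varphi$ if and only if $(A,\bar P)\models\varphi^*$.*

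*Proof.* Write $\varphi$ using only existential quantifiers and Boolean connectives. List its subformulas that begin with a quantifier as $\theta_1,\dots,\theta_m$, inner ones first.

The predicates $\bar P$ encode maps $\lambda_1,\mu_1,\dots,\lambda_m,\mu_m:A\to\{0,1,2\}$. Let the sentence $\gamma_0$ say that they do. Put
$$\pi_j(a)=(\lambda_1(a),\mu_1(a),\dots,\lambda_j(a),\mu_j(a)),$$
and compare these tuples lexicographically. Comparisons between $\pi_j(x)$ and $\pi_j(y)$ are quantifier-free formulas over $\bar P$.

A linear order *respects* $\pi_j$ if $\pi_j(a)<\pi_j(b)$ implies $a<b$. Such orders exist, and they also respect $\pi_{j-1}$.

We construct order-free $\mathrm{FO}^2$ formulas $\theta_j^*$ and sentences $\gamma_j$, mentioning only $\sigma$ and $\pi_j$, with these properties:

- (a) every finite expansion satisfying $\gamma_1,\dots,\gamma_{j-1}$ has a choice of $\lambda_j,\mu_j$ satisfying $\gamma_j$;
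- (b) if $\gamma_1,\dots,\gamma_j$ hold and $<$ respects $\pi_j$, then $\theta_j$ and $\theta_j^*$ agree under every assignment.

Up to exchanging the variables, $\theta_j=\exists y\,\alpha(x,y)$, where $\alpha$ is a Boolean combination of atoms and earlier formulas $\theta_i$. Replace each such $\theta_i$ by $\theta_i^*$, and replace $x<x$ and $y<y$ by false. Now split into the cases $y=x$, $y<x$ and $x<y$, and substitute truth values for the remaining order atoms. Under the hypothesis of (b), $\theta_j$ is equivalent to
$$\exists y\,\alpha^{=}\ \lor\ \exists y\,(y<x\land\alpha^-)\ \lor\ \exists y\,(x<y\land\alpha^+).$$
Here $\alpha^=,\alpha^-,\alpha^+$ are order-free and mention only $\sigma$ and $\pi_{j-1}$. We include the conjunct $x=y$ in $\alpha^=$, and the conjunct $x\ne y$ in $\alpha^-$ and $\alpha^+$.

Let $\gamma_j$ be the conjunction of
$$\forall x\,\bigl[\exists y\,(\pi_j(y)=\pi_j(x)\land\alpha^-)\to\exists y\,(\pi_j(y)<\pi_j(x)\land\alpha^-)\bigr],$$
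$$\forall x\,\bigl[\exists y\,(\pi_j(y)=\pi_j(x)\land\alpha^+)\to\exists y\,(\pi_j(y)>\pi_j(x)\land\alpha^+)\bigr],$$
and let
$$\theta_j^*=\exists y\,\alpha^=\ \lor\ \exists y\,(\pi_j(y)<\pi_j(x)\land\alpha^-)\ \lor\ \exists y\,(\pi_j(y)>\pi_j(x)\land\alpha^+).$$

For (a), obtain $\lambda_j$ by applying Lemma 4 to the digraph
$$\{(a,b):\alpha^-(a,b),\ \pi_{j-1}(a)=\pi_{j-1}(b)\}.$$
Then put $\mu_j=2-\lambda$, where $\lambda$ comes from Lemma 4 applied to
$$\{(a,b):\alpha^+(a,b),\ \pi_{j-1}(a)=\pi_{j-1}(b),\ \lambda_j(a)=\lambda_j(b)\}.$$
These choices ensure the first and the second conjunct of $\gamma_j$, respectively.

For (b), a witness $y<x$ for $\alpha^-$ satisfies $\pi_j(y)\le\pi_j(x)$. By $\gamma_j$, there is then a witness with $\pi_j(y)<\pi_j(x)$. Conversely, any such witness satisfies $y<x$. The case of $\alpha^+$ is symmetric.

Finally, let $\gamma=\gamma_0\land\dots\land\gamma_m$. Obtain $\varphi^*$ by replacing the outermost formulas $\theta_j$ of $\varphi$ by $\theta_j^*$ and taking the universal closure. Then (1) follows from (a), and (2) holds for any order respecting $\pi_m$. ∎

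*Proof of Theorem B.* Let $\varphi$ be order-invariant, and let $\bar Q$ be a disjoint copy of $\bar P$. Consider the $\mathrm{FO}^2$ sentence
$$\gamma(\bar P)\land\varphi^*(\bar P)\land\gamma(\bar Q)\land\neg\varphi^*(\bar Q).$$
It has no finite model, since Lemma 5(2) would give two orders on one finite structure that disagree on $\varphi$. By the finite model property, it has no model at all.

Craig interpolation yields an FO sentence $\psi$ over $\sigma$ with
$$\gamma(\bar P)\land\varphi^*(\bar P)\ \models\ \psi\ \models\ \gamma(\bar Q)\to\varphi^*(\bar Q).$$
Given a finite $A$, take an expansion satisfying $\gamma$. By the two entailments, $A\models\psi$ if and only if this expansion satisfies $\varphi^*$. By Lemma 5(2) and invariance, this holds if and only if $A\models\varphi$.

One finds $\psi$ by enumerating candidate sentences together with proofs of the two entailments. ∎

The finite model property is where invariance on *all* finite structures is needed. This is why the theorem is consistent with the example in [3, §4].

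## 4. Failure of Hanf locality: proof of Theorem C

The sentence will distinguish the trivial double cover of a toroidal grid from a twisted double cover. These are locally isomorphic, and telling them apart requires quantification over the subsets of one long cycle. We add sparse random edges so that *every* linear order makes this quantification possible on some cycle.

Representing relations by elements follows Gurevich's example. A union bound over all orders of a sparse random structure is a classical device; compare [13].

### 4.1 Good bases

A *base* is a nonempty finite structure $(V,s,t,F,G)$, where $s,t$ are commuting permutations generating a transitive group and $F,G$ are binary relations. Functions are represented by their graphs. For a binary relation $\rho$, write $\rho(u)=\{v:(u,v)\in\rho\}$ for its *row* at $u$.

Fix a linear order $<$ on $V$ and an element $y$ with $G(y)\neq\emptyset$. The *rounding* of $w\in V$ is the least element of $G(y)$ that is at least $w$, or $\min G(y)$ if there is none. Let $\operatorname{code}_y(v)\subseteq G(y)$ be the set of roundings of the elements of $F(v)$. For $\rho\subseteq G(y)^2$, put
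$$D_y(\rho)=\{v\in V:\ \operatorname{code}_y(v)=\rho(u)\text{ for some }u\in G(y)\}.$$
This set is first-order definable from $<$, $y$ and $\rho$.

A base is *good* if for every linear order on $V$ there are an element $y$ with $G(y)\neq\emptyset$ and an $s$-orbit $C$ such that every subset of $C$ equals $D_y(\rho)$ for some $\rho\subseteq G(y)^2$. Being a good base is expressible in second-order logic with quantifiers over binary relations.

The *grid* of a base is the undirected graph formed by its $s$-edges and $t$-edges.

**Lemma 6.** *For every $r\ge1$ there are $\ell,m$ and a good base on $V=\mathbb Z_\ell\times\mathbb Z_m$, with $s(i,j)=(i+1,j)$ and $t(i,j)=(i,j+1)$, such that every grid-connected subset of a radius-$r$ ball of the base has fewer than $\ell$ elements.*

*Proof.* Let $\ell=2(2r+1)^2+1$ and $N=\ell m$, and let $m\to\infty$. Implicit constants may depend on $r$. Put $\delta=\lceil(\log_2N)^2\rceil$ and $b=8\delta$. For each $v$, let $F(v)$ be the set of values of $\delta$ uniform samples from $V$, and let $G(v)$ be the set of values of $b^2$ uniform samples. All samples are independent. We show that each requirement fails with probability $o(1)$.

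**Goodness.** Fix an order, and cut $V$ into $b$ intervals of sizes between $N/(2b)$ and $2N/b$. Call $y$ *spread* if $G(y)$ meets every interval. The elements fail to be spread independently, each with probability at most $be^{-b/2}\le2^{-\delta}$. So a spread element exists except with probability at most $2^{-\delta N}$.

Condition on $G$, and fix a spread $y$. The elements with a given rounding lie in at most two intervals, so there are at most $4N/b=N/(2\delta)$ of them. Codes are nonempty and have at most $\delta$ elements. Hence $\operatorname{code}_y(v)$ takes any prescribed value with probability at most $2^{-\delta}$. The codes of different elements are independent.

Call $v$ a *repeat* if its code equals that of a smaller element. Given all earlier codes, this has probability at most $N2^{-\delta}$. The probability of at least $m/2$ repeats is therefore at most
$$2^N(N2^{-\delta})^{m/2}=2^{-\Omega(N\log^2N)}.$$

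Suppose there are fewer than $m/2$ repeats. Then fewer than $m$ elements share their code with another element. So one of the $m$ orbits of $s$, say $C$, consists of elements with unique codes. Since $|G(y)|\ge b\ge\ell$, the codes of any $C'\subseteq C$ can be listed as rows of a relation $\rho\subseteq G(y)^2$ whose other rows are empty. Then $D_y(\rho)=C'$.

A fixed order thus violates goodness with probability $2^{-\Omega(N\log^2N)}$. There are only $N!\le 2^{N\log_2N}$ orders, so the base is good with probability $1-o(1)$.

**Balls.** Suppose $N_r(x)$ contains a grid-connected set of size at least $\ell$. It then contains one, $U$, of size exactly $\ell$. In a breadth-first search tree rooted at $x$, let $K$ be the union of the paths from $x$ to $U$. This is a tree of depth at most $r$ with at most $\ell r+1$ vertices. Let $e$ be the number of its non-grid edges.

Deleting those edges leaves $e+1$ subtrees. Each lies in a grid ball of radius $r$, so it has at most $(2r+1)^2$ vertices. Hence $U$ meets at least three of the subtrees. Since $U$ is grid-connected, the vertex set of $K$ induces at most $e-1$ components in the grid.

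For fixed $e\le\ell r$, there are $O(N^{e-1})$ sets of at most $\ell r+1$ vertices with at most $e-1$ grid components. In each, there are $O(1)$ choices of $e$ distinct unordered pairs. Distinct pairs require distinct samples. So all $e$ pairs are $F$- or $G$-edges with probability at most $(2(\delta+b^2)/N)^e$. Summing over $e$, the failure probability is $(\log N)^{O(1)}/N=o(1)$. ∎

### 4.2 The sentence

The vocabulary has unary symbols $Y,W$, binary symbols $s,t,F,G,\nu,p,S,T$, and a ternary symbol $M$. An element $z$ *represents* the relation $M_z=\{(u,v):M(z,u,v)\}$.

We impose four conditions, each first-order on finite structures. The first three certify that a base is good by checking a distant copy of it.

**(A1)** The relation $\nu$ is a partial injection on $Y$. Let $V$ be the set of elements of $Y$ with no $\nu$-predecessor, and $V^*$ the set of those with no $\nu$-successor. Each $E\in\{s,t,F,G\}$ is contained in $Y^2$ and satisfies:

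- $E(u,v)$ implies $(u\in V\Leftrightarrow v\in V)$ and $(u\in V^*\Leftrightarrow v\in V^*)$;
- $E(u,v)\Leftrightarrow E(\nu u,\nu v)$ whenever $\nu u$ and $\nu v$ are both defined.

In a finite structure, following $\nu$ to the end gives a bijection $V\to V^*$. By (A1), related elements stay related and reach the end simultaneously, both forwards and backwards. So this bijection is an isomorphism for $s,t,F,G$.

**(A2)** For $X=V^*$, and for $X=G(y)$ with $y\in V$, every subset of $X^2$ is represented.

To express this, say that $\emptyset$ is represented, and that $M_z\cup\{(u,v)\}$ is represented whenever $M_z\subseteq X^2$ and $u,v\in X$.

**(A3)** The restriction of $s,t,F,G$ to $V^*$ is a good base.

Given (A2), this is first-order: replace quantifiers over relations on $V^*$ by quantifiers over their representatives. It follows that $V$ also carries a good base.

**(A4)** The relation $p$ is a map from $W$ onto $V$ whose fibres have size two. The relations $S,T$ are commuting permutations of $W$ with $pS=sp$ and $pT=tp$.

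A *section* is a nonempty $S$-closed subset of $W$ on which $p$ is injective.

If a section exists, then one exists over every $s$-orbit of $V$. Indeed, a section contains an $S$-orbit $O$, which is a section over the $s$-orbit $p(O)$. Then $T(O)$ is a section over $t(p(O))$, and $t$ permutes the $s$-orbits transitively.

Let $\psi$ be the first-order sentence with order that says the following. There are $y\in V$ with $G(y)\ne\emptyset$, and elements $z_0,z_1$ representing subsets of $G(y)^2$, such that
$$\{\min p^{-1}(v):v\in D_y(M_{z_0})\}\ \cup\ \{\max p^{-1}(v):v\in D_y(M_{z_1})\}$$
is a section. Let $\varphi$ be the conjunction of (A1)–(A4) and $\psi$.

**Lemma 7.** *Under any linear order, a finite structure satisfies $\varphi$ if and only if it satisfies (A1)–(A4) and has a section. In particular, $\varphi$ is order-invariant.*

*Proof.* The forward direction is immediate. Conversely, fix an order, and take $y$ and $C$ given by the goodness of the base on $V$. Choose a section over $C$. Let $C_0$ be the set of $v\in C$ where it uses the smaller element of the fibre, and let $C_1=C\setminus C_0$. By goodness and (A2), $C_0=D_y(M_{z_0})$ and $C_1=D_y(M_{z_1})$ for suitable $z_0,z_1$. These witness $\psi$. ∎

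### 4.3 The two structures

Given $r\ge1$, take a base $V=\mathbb Z_\ell\times\mathbb Z_m$ from Lemma 6 for radius $4r$. The structures $A$ and $B$ have the same universe, made of three disjoint parts.

- $Y$ consists of copies of the base numbered $0,\dots,2r$, and $\nu$ maps each copy identically to the next. Copy $0$ is $V$, and copy $2r$ is $V^*$.
- There is one new element representing each relation required by (A2). The relation $M$ has no other tuples.
- $W=V\times\mathbb Z_2$, with $p(v,\varepsilon)=v$ and $T(v,\varepsilon)=(tv,\varepsilon)$.

The structures differ only in $S$. In $A$, we put $S(v,\varepsilon)=(sv,\varepsilon)$. In $B$ we do the same, except that $S(v,\varepsilon)=(sv,\varepsilon+1)$ when the first coordinate of $v$ is $\ell-1$.

Both structures satisfy (A1)–(A4), and $A$ has a section. In $B$ every $S$-orbit covers an $s$-orbit twice, so $B$ has no section. By Lemma 7, $A\models\varphi$ and $B\not\models\varphi$.

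It remains to show that the identity map witnesses $A\leftrightarrows_r B$. Fix an element $a$. Let $W_a$ be the set of elements of $W$ within distance $r$ of $a$ in $A$ or in $B$. If $W_a=\emptyset$, the two $r$-neighbourhoods of $a$ are identical. So assume $W_a\neq\emptyset$.

Any two elements of $W_a$ are joined by a walk of length at most $2r$ in the union of the two Gaifman graphs. Such a walk cannot reach $V^*$, which is at distance $2r+1$ from $W$. Project the walk to $V$ as follows:

- send each copy of $v$ to $v$;
- send $w\in W$ to $p(w)$;
- send a representative $z$ to some $y\in V$ with $M_z\subseteq G(y)^2$.

Consecutive elements of the walk have projections at distance at most $2$ in the base. Therefore $U=p(W_a)$ lies in a ball of radius $4r$ of the base.

By Lemma 6, each grid component $K$ of $U$ has fewer than $\ell$ elements. So it omits some first coordinate $i_K\in\{0,\dots,\ell-1\}$. For $(i,j)\in K$, put $\eta(i,j)=0$ if $i<i_K$ and $\eta(i,j)=1$ if $i>i_K$.

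Along grid edges inside $U$, the value of $\eta$ changes exactly on the edges between first coordinates $\ell-1$ and $0$. Hence the map $(v,\varepsilon)\mapsto(v,\varepsilon+\eta(v))$, extended by the identity outside $W$, is an isomorphism
$$A[\Omega]\to B[\Omega],\qquad\text{where }\Omega=(A\setminus W)\cup p^{-1}(U).$$
After replacing $\eta$ by $\eta+1$ if necessary, this isomorphism fixes $a$. The set $\Omega$ contains the $r$-ball of $a$ in both structures. So the map restricts to an isomorphism between the two pointed $r$-neighbourhoods of $a$. This proves Theorem C. ∎
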